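\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{obs}[theo]{Observation}
\newtheorem{rem}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LC}{\textsf{\upshape C}}
\newcommand{\ISO}{\textsc{ISO}}
\newcommand{\conc}{\,\widehat{\ }\,}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\unsat}{\mathrm{unsat}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title{Robust Isomorphism and Linear Equations}
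\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that graph isomorphism does not tolerate noise. O'Donnell,
Wright, Wu and Zhou proved that the robust isomorphism problem is hard
under an average-case hypothesis, with a small constant gap. We remove
the hypothesis and obtain the full gap. For every $\epsilon>0$ we give
(a)~a proof that it is NP-hard to tell pairs of bounded-degree graphs
that share a $(1-\epsilon)$-fraction of their edges under some bijection
from pairs that share at most an $\epsilon$-fraction under every
bijection;
(b)~pairs of the second kind that survive a linear number of levels of
the Sherali--Adams, Weisfeiler--Leman and Lasserre hierarchies, and hence
a linear lower bound for testing isomorphism in the bounded-degree model.
We also treat dense graphs. There a logarithmic number of levels is
needed, and under the exponential time hypothesis the edit distance has no
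polynomial-time additive approximation scheme. All results come from one
construction, which turns assignments to a linear system into integral and
fractional solutions of the isomorphism equations, and turns bijections
into strategies for a game.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the isomorphism problem for graphs that are only approximately
isomorphic. Suppose that two graphs have the same number of vertices and
the same number of edges. Their \emph{overlap} is the largest fraction of
the edges of the first that a bijection can map to edges of the second.
Whether the overlap is $1$ can be decided in quasipolynomial
time~\cite{bab16}, and for bounded degree in polynomial
time~\cite{luk82}. The \emph{robust} isomorphism problem asks what
remains of this if the overlap is only promised to be at least
$1-\epsilon$. Can we still find a bijection that preserves most of the
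edges, or at least some fixed fraction of them?

Approximate versions of isomorphism have a considerable literature
(e.g.~\cite{afk02,akkv12,grw18,mms14}). Most of its hardness results
concern instances that are far from isomorphic even in the positive case.
The robust problem was addressed by O'Donnell, Wright, Wu and
Zhou~\cite{owwz14}, who built on the construction of Cai, F\"urer and
Immerman~\cite{cfi92} to prove the following:
\begin{enumerate}
\item under Feige's hypothesis on random 3XOR instances, there is an
$\epsilon_0>0$ such that, however small $\epsilon>0$ is, no efficient
algorithm distinguishes overlap at least $1-\epsilon$ from overlap below
$1-\epsilon_0$;
\item there are $N$-vertex graphs with overlap below $1-10^{-14}$ that
are not distinguished by $\Omega(N)$ levels of the Lasserre hierarchy
(see also~\cite{css14} for the bound on the levels).
\end{enumerate}
As far as we know, these have remained the strongest statements of their
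kind. They leave two questions open. Is the robust problem NP-hard? And
is the hardness confined to overlaps close to~$1$?

We answer both. For every $\epsilon>0$ it is NP-hard to distinguish
overlap at least $1-\epsilon$ from overlap at most $\epsilon$, even for
bipartite graphs of bounded degree (Theorem~\ref{nphard}). So a
vanishing amount of noise makes it hard to recover any fixed fraction of
the edges. Likewise, there are bounded-degree graphs of overlap at most
$\epsilon$ that are not distinguished by $\Omega(N)$ levels of the
Sherali--Adams or Lasserre hierarchies (Theorem~\ref{gapthm}). The
latter result also determines the query complexity of testing isomorphism
in the bounded-degree model. Goldreich~\cite{gol19} found it to be about
$N^{1/2}$ against a fixed graph and about $N^{2/3}$ for two input graphs,
provided that all components are small, and left the general case open.
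In general it is linear in both versions (Corollary~\ref{testcor}).

For dense graphs it is natural to measure errors relative to $N^2$.
Arora, Frieze and Kaplan~\cite{afk02} approximate the edit distance up to
$\epsilon N^2$ in time $N^{O(\log N/\epsilon^2)}$. This regime was
recently revisited by Dahan, Grohe, Neuen and Novotn\'y~\cite{dgnn26},
who relate it to VC dimension and to the Weisfeiler--Leman algorithm. We
show that the logarithm is needed. Graphs at edit distance $\Omega(N^2)$
can survive $\Omega(\log N)$ levels, and under the exponential time
hypothesis the exponent $\log N$ cannot be lowered to
$(\log N)^{1-\delta}$ (Theorem~\ref{densethm}).

Our lower bounds for the hierarchies use the idea, developed by Atserias and
Maneva~\cite{am13}, Malkin~\cite{mal14} and Grohe and Otto~\cite{go15},
that solutions of the relaxed isomorphism equations and strategies in
pebble games are two forms of the same object. A
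system of linear constraints gives rise to two graphs, one for the system
and one for its homogeneous version, as in~\cite{cfi92,owwz14,ad19}. An
assignment that violates few constraints gives a bijection that breaks
few edges. Consistent distributions on local assignments give a solution
of the equations of Grohe and Otto, and hence equivalence in counting
logic. To show that the graphs are far apart, we read a bijection as a strategy in a
one-round game for two provers.

This last step is where our argument departs from earlier ones. A small
constant gap can be had by comparing a parameter such as the independence
number on the graphs of~\cite{ad19}, but this cannot force the overlap
towards~$0$. The proof in~\cite{owwz14} uses random instances to show
that a good bijection leaves most constraints in place. Gadgets that pin
the constraints in place are of no use for the full gap, because their own
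edges count towards the overlap. We allow the bijection to move
constraints freely. It only has to respect a constant number of colours,
and these can be encoded in the vertex degrees, so that every edge still
takes part in the game. The gap is then amplified by parallel repetition
of the game.

\section{Distances, counting logics and linear equations}

Graphs are finite, simple and undirected. Let $G$ and $H$ be graphs with
$N$ vertices each and adjacency matrices $A$ and $B$. A pair $\{u,v\}$ of
vertices of $G$ is an \emph{error} of a bijection
$\phi\colon V(G)\to V(H)$ if $A_{uv}\neq B_{\phi(u)\phi(v)}$. The
\emph{edit distance} $\dist(G,H)$ is the least number of errors of a
bijection. An edge of $G$ is \emph{preserved} if it is mapped to an edge.
If both graphs have $e>0$ edges, their \emph{overlap} $\ov(G,H)$ is the
largest fraction of edges that a bijection preserves. Thus
$\dist(G,H)=2e(1-\ov(G,H))$.

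We write $G\equiv_\LC^kH$ if the two graphs satisfy the same sentences of
first-order logic with counting quantifiers and $k$ variables. Consider
the following system, with variables $X_p$ for the sets
$p\subseteq V(G)\times V(H)$ of size at most $k$. Here $p\conc vw$ stands
for $p\cup\{(v,w)\}$, and $v$ and $w$ range over $V(G)$ and $V(H)$.

\begin{center}
\framebox{\begin{minipage}{0.9\textwidth}
$\ISO(k-1/2)$
\begin{align*}
X_\emptyset&=1,\qquad X_p\geq0&&\text{for }|p|\leq k,\\
X_p&=\textstyle\sum_{w'}X_{p\conc vw'}=\sum_{v'}X_{p\conc v'w}
&&\text{for }|p|<k,\\
\textstyle\sum_{v'}A_{vv'}X_{p\conc v'w}
&=\textstyle\sum_{w'}X_{p\conc vw'}B_{w'w}
&&\text{for }|p|<k-1.
\end{align*}
\end{minipage}}
\end{center}

The equations in the second and third line are called \emph{continuity}
and \emph{compatibility} equations.

\begin{theo}[Grohe and Otto~\cite{go15}]\label{gothm}
For $k\geq2$, the system $\ISO(k-1/2)$ has a real solution if, and only
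if, $G\equiv_\LC^kH$.
\end{theo}

The system contains level $k-1$ of the Sherali--Adams hierarchy for
isomorphism. Moreover, $\equiv_\LC^k$ is the equivalence computed by the
Weisfeiler--Leman algorithm on $(k-1)$-tuples~\cite{cfi92}, and it
implies that level $\Omega(k)$ of the Lasserre hierarchy is
feasible~\cite{af23,rs24}. We therefore state all lower bounds for these
hierarchies in terms of $\equiv_\LC^k$.

We need two results from complexity theory. In the first, the bound on the
number of equations is due to Moshkovitz and Raz; we use it only in
Section~\ref{densesec}.

\begin{theo}[H{\aa}stad~\cite{has01}, Moshkovitz and Raz~\cite{mr10}]
\label{pcpthm}
For every $\eta>0$ there is a polynomial-time reduction that maps a 3-CNF
formula with $n$ clauses to a list of $n^{1+o(1)}$ equations $x+y+z=b$
over $\F_2$ with the following properties. If the formula is satisfiable,
some assignment violates at most an $\eta$-fraction of the equations.
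Otherwise every assignment violates at least a quarter of them.
\end{theo}

In a \emph{two-prover game} a referee draws a pair of questions and sends
one to each prover. Each prover answers as a function of the question
received, and the referee checks a condition on the questions and answers.
The \emph{value} is the largest probability of acceptance. It does not
increase if the provers may use randomness. In the $k$-fold
\emph{parallel repetition} the referee draws $k$ pairs independently,
sends each prover $k$ questions at once, and accepts if all $k$ conditions
hold.

\begin{theo}[Raz~\cite{raz98}]\label{razthm}
For every $\gamma>0$ and $a\in\mathbb N$ there is a $\rho<1$ such that, if
a game has value at most $1-\gamma$ and at most $a$ possible answers for
each prover, then its $k$-fold parallel repetition has value at most
$\rho^k$.
\end{theo}

The \emph{exponential time hypothesis} (ETH) says that satisfiability of
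3-CNF formulae with $n$ clauses cannot be decided in time $2^{o(n)}$;
see~\cite{ipz01} for the equivalence with its other forms.

\section{Linear systems and their companions}

\subsection{The companions}

A \emph{code} is a subgroup $C$ of $\Gamma^r$, for a non-trivial finite
abelian group $\Gamma$, such that each of the $r$ coordinate projections
maps $C$ onto $\Gamma$.

\begin{defn}
A \emph{system} $S$ over $C$ consists of a set of variables, partitioned
into \emph{sorts} $V_1,\ldots,V_r$, and a non-empty list of
\emph{constraints}. A constraint $c$ has a variable $x_{c,i}\in V_i$ for
each $i\in[r]$ and a right-hand side $b_c\in\Gamma^r$. An assignment $t$
with values in $\Gamma$ \emph{satisfies} $c$ if
\[
t(c):=\bigl(t(x_{c,1}),\ldots,t(x_{c,r})\bigr)\in b_c+C.
\]
We assume that every variable occurs in some constraint. The system is
\emph{$\Delta$-bounded} if every variable occurs in at most $\Delta$
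constraints. By $\unsat(S)$ we denote the least fraction of constraints
violated by an assignment.
\end{defn}

With $S$ we associate two coloured bipartite graphs $\CX^0(S)$ and
$\CX(S)$, its \emph{companions}. We call their vertices \emph{nodes}.
\begin{itemize}
\item Both have the \emph{variable nodes} $(x,a)$ for all variables $x$
and all $a\in\Gamma$.
\item The \emph{constraint nodes} of $\CX^0(S)$ are the pairs
$(c,\alpha)$ with $\alpha\in C$. Those of $\CX(S)$ are the pairs
$(c,\alpha)$ with $\alpha\in b_c+C$.
\item In both, $(c,\alpha)$ is adjacent to $(x_{c,i},\alpha_i)$ for each
$i\in[r]$.
\item In both, the colour of $(x,a)$ is the sort of $x$, and the colour of
$(c,\alpha)$ is the coset $b_c+C$.
\end{itemize}
Note that the colours of $\CX^0(S)$ remember the right-hand sides,
although its edges do not. The number of colours is bounded in terms of
$\Gamma$ and $r$. The two companions have equally many nodes of each
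colour and equally many edges, and no node is isolated.

An assignment $t$ determines a colour-preserving bijection $\sigma^t$ from
$\CX^0(S)$ to $\CX(S)$, the \emph{shift} by $t$:
\[
\sigma^t(x,a)=(x,a+t(x)),\qquad
\sigma^t(c,\alpha)=
\begin{cases}
(c,\alpha+t(c))&\text{if $t$ satisfies $c$,}\\
(c,\alpha+b_c)&\text{otherwise.}
\end{cases}
\]

\begin{obs}\label{shiftobs}
Every error of $\sigma^t$ consists of a node of a violated constraint $c$
and a node of one of the variables of $c$. The restriction of $\sigma^t$
to the nodes of a constraint or variable depends only on the values of $t$
on the variables concerned.
\end{obs}

\subsection{The isomorphism game}

The following game is a one-sided variant of the isomorphism game of
Atserias et al.~\cite{amrssv19}. A round is played as follows.
\begin{enumerate}
\item The referee draws an edge of $\CX^0(S)$ uniformly at random. That
is, he draws a constraint $c$, a word $\alpha\in C$ and an index
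$i\in[r]$.
\item The first prover receives $(c,\alpha)$ and answers with some
$f(c,\alpha)\in b_c+C$.
\item The second prover receives $(x_{c,i},\alpha_i)$ and answers with
some $g(x_{c,i},\alpha_i)\in\Gamma$.
\item The referee accepts if $f(c,\alpha)_i=g(x_{c,i},\alpha_i)$.
\end{enumerate}
We write $\val(S)$ for the value of this game. It is important that
$f(c,\cdot)$ and $g(x,\cdot)$ are arbitrary functions. They need not be
injective, let alone shifts.

\subsection{From local solutions to $\LC^k$-equivalence}

An assignment to a set $U$ of variables is a \emph{local solution} if it
satisfies every constraint whose variables all lie in $U$. The system $S$
is \emph{$\ell$-consistent} if for each set $U$ of at most $\ell$
variables there is a probability distribution $\mu_U$ on the local
solutions on $U$, such that $\mu_{U'}$ is the marginal of $\mu_U$ whenever
$U'\subseteq U$.

\begin{defn}
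Graphs $G,H$ form an \emph{$s$-local pair} for $S$ if their vertex sets
are partitioned into \emph{fibres} $(G_i)_{i\in I}$ and $(H_i)_{i\in I}$
such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item Each $i\in I$ has a \emph{scope} $U_i$ of at most $s$ variables, and
each local solution $t$ on $U_i$ determines a bijection
$\sigma_i^t\colon G_i\to H_i$.
\item For all $i,j\in I$, not necessarily distinct, and every local
solution $t$ on $U_i\cup U_j$, the map $\sigma_i^t\cup\sigma_j^t$
preserves adjacency and non-adjacency.
\end{enumerate}
\end{defn}

The next lemma averages the shifts, as in~\cite{owwz14}.
Theorem~\ref{gothm} spares us the analysis of a pebble game on each of the
graphs constructed later.

\begin{lem}\label{fraclem}
Let $k\geq2$. If $S$ is $ks$-consistent and $G,H$ is an $s$-local pair for
$S$, then $G\equiv_\LC^kH$.
\end{lem}

\begin{proof}
We solve $\ISO(k-1/2)$. Put $X_p:=0$ if $p$ contains a pair whose
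components lie in fibres with different indices. Otherwise let $U$ be a
set of at most $ks$ variables that contains the scopes of the fibres met
by $p$, draw $t$ from $\mu_U$, and put
\[
X_p:=\Pr[\,p\subseteq\sigma^t\,],
\]
where $\sigma^t$ is the union of those $\sigma_i^t$ with $U_i\subseteq U$.
As the marginals agree, this does not depend on the choice of $U$. Clearly
$X_\emptyset=1$ and $X_p\geq0$. If $p$ is of the first kind, all terms in
the equations for $p$ vanish. So let $p$ be of the second kind.

For the continuity equations let $|p|<k$ and $v\in G_i$, and choose $U$ to
contain $U_i$ as well. Exactly one of the events $\sigma^t(v)=w'$, for
$w'\in H_i$, occurs. Hence $X_p=\sum_{w'}X_{p\conc vw'}$. The other sum is
treated in the same way, since the $\sigma_i^t$ are bijections.

For the compatibility equations let $|p|<k-1$, $v\in G_i$ and $w\in H_j$,
and choose $U$ to contain $U_i$ and $U_j$ as well. Then
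\begin{align*}
\textstyle\sum_{v'}A_{vv'}X_{p\conc v'w}
&=\Pr\bigl[\,p\subseteq\sigma^t\text{ and $v$ is adjacent to }
(\sigma^t)^{-1}(w)\,\bigr],\\
\textstyle\sum_{w'}X_{p\conc vw'}B_{w'w}
&=\Pr\bigl[\,p\subseteq\sigma^t\text{ and $\sigma^t(v)$ is adjacent to }
w\,\bigr].
\end{align*}
By~(ii) the two events are the same.
\end{proof}

\section{Sparse graphs}

\subsection{From colours to degrees}

A colour-preserving bijection between the companions is a strategy in the
isomorphism game, wherever it sends the individual constraints and
variables. We now remove the colours. Each node is replaced by a number of
copies that depends on its colour, and each edge by a number of copies
that does not. Vertices of different colours then have very different
degrees.

\begin{lem}\label{degreelem}
Fix a code $C\leq\Gamma^r$, a bound $\Delta$ and $\delta>0$. There are a
number $d$ and a polynomial-time algorithm that maps a $\Delta$-bounded
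system $S$ over $C$ with $m$ constraints to uncoloured bipartite graphs
$G,H$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The graphs have the same number $\Theta(m)$ of vertices and the same
number of edges, and all degrees lie between $1$ and $d$.
\item $1-\unsat(S)\leq\ov(G,H)\leq\val(S)+\delta$.
\item $G,H$ is an $r$-local pair for $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Number all possible colours, of constraint nodes and of variable nodes
together, by $1,\ldots,K$. Write $j(u)$ for the number of the colour of a
node $u$. The degrees in the companions lie between $1$ and
$D:=\max(r,\Delta|C|)$. Put
\[
M:=\lceil4D/\delta\rceil,\qquad L:=M^K,\qquad \Omega:=\Z_L\times\Z_L,
\]
and define $\pi_j\colon\Omega\to\Z_L\times\Z_{M^j}$ by
\[
\pi_j(y,z):=
\begin{cases}
(y,\;z\bmod M^j)&\text{if $j$ is a colour of constraint nodes,}\\
(z,\;y\bmod M^j)&\text{if $j$ is a colour of variable nodes.}
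\end{cases}
\]
The map $\pi_j$ takes each value exactly $M^{K-j}$ times.

The graph $G$ has the vertices $(u,\xi)$, for nodes $u$ of $\CX^0(S)$ and
$\xi\in\Z_L\times\Z_{M^{j(u)}}$. For every edge $uv$ of $\CX^0(S)$ and
every $\omega\in\Omega$ it has the edge
\begin{equation}\label{edgeeq}
\bigl\{(u,\pi_{j(u)}(\omega)),\;(v,\pi_{j(v)}(\omega))\bigr\}.
\end{equation}
One end of this edge determines the first component of $\omega$, and the
other end determines the second. So the edges of $G$ correspond
bijectively to the pairs consisting of an edge of $\CX^0(S)$ and an
element of $\Omega$. The graph $H$ is obtained from $\CX(S)$ in the same
way. In both graphs the degree of $(u,\xi)$ is $\deg(u)M^{K-j(u)}$. This
proves~(a), with $d:=DL$.

A shift $\sigma^t$ lifts to the bijection
$(u,\xi)\mapsto(\sigma^t(u),\xi)$, which preserves the same fraction of
edges. All constraints account for equally many edges, so
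Observation~\ref{shiftobs} gives the first inequality in~(b). It also
gives~(c). Here the fibres are indexed by the constraints and the
variables, and the scope of a constraint is the set of its variables.

It remains to bound the number of edges preserved by an arbitrary
bijection $\phi$. Let $e$ be the number of edges of $G$. For the purpose
of this proof, $(u,\xi)$ retains the colour of $u$. Call a vertex $v$ of
$G$ \emph{bad} if $v$ and $\phi(v)$ have different colours. In that case
their degrees differ by a factor of at least $M/D\geq4/\delta$. The number
of preserved edges with a bad end is therefore at most
\[
\sum_{v\text{ bad}}\min\bigl(\deg v,\deg\phi(v)\bigr)
\;\leq\;\frac{\delta}{4}\sum_{v}\bigl(\deg v+\deg\phi(v)\bigr)
\;=\;\delta e.
\]

To count the other preserved edges, fix $\omega\in\Omega$ and let the
provers play as follows. A prover who receives the node $u$ looks at the
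vertex $(u,\pi_{j(u)}(\omega))$. If it is bad, the prover gives any legal
answer. Otherwise its image under $\phi$ is a copy of a node $u'$ of
$\CX(S)$ with the colour of $u$, and the prover answers with the second
component of $u'$. This answer is legal: if $u=(c,\alpha)$ and
$u'=(c',\beta)$, then $\beta\in b_{c'}+C=b_c+C$.

Suppose that the referee draws the edge between $u=(c,\alpha)$ and
$v=(x_{c,i},\alpha_i)$, and that the edge~\eqref{edgeeq} is preserved and
has no bad end. Then $u'=(c',\beta)$ and $v'=(x',a)$ are adjacent in
$\CX(S)$, and $x'$ has sort $i$. Hence $\beta_i=a$, and the referee
accepts. So for each $\omega$, at most a fraction $\val(S)$ of the
edges~\eqref{edgeeq} are preserved and have no bad end. Altogether $\phi$
preserves at most $(\val(S)+\delta)e$ edges.
\end{proof}

\subsection{NP-hardness}

Let $C_0:=\{\alpha\in\F_2^3\colon\alpha_1+\alpha_2+\alpha_3=0\}$. A system
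over $C_0$ is a list of equations $x+y+z=b$ whose three variables come
from three different sorts. We first bring the equations of
Theorem~\ref{pcpthm} into this form. The degree reduction is that of
Papadimitriou and Yannakakis~\cite{py91}.

\begin{lem}\label{normallem}
There are constants $\Delta_0$ and $\kappa>0$ and a polynomial-time
algorithm that maps a list $E$ of $m$ equations $x+y+z=b$ over $\F_2$ to a
$\Delta_0$-bounded system $S$ over $C_0$ with $\Theta(m)$ constraints,
such that
\[
\kappa\cdot\unsat(E)\leq\unsat(S)\leq\unsat(E).
\]
\end{lem}

\begin{proof}
Give every occurrence of a variable its own copy of that variable. Connect
the copies of each variable by a multigraph of bounded degree in which
every set of at most half of the vertices has at least as many outgoing
edges as elements. Such expanders can be constructed in polynomial time
for every size. For each of their edges $uv$ add fresh variables $y,z$ and
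the equations $u+y+z=0$ and $v+y+z=0$. There are now $\Theta(m)$
equations, and each variable occurs a bounded number of times.

An assignment for $E$ extends to the new list without further violations.
Conversely, given an assignment for the new list, give each old variable
the majority value of its copies. The number of copies in the minority is
at most the number of expander edges whose ends disagree, and hence at
most the number of violated added equations. Each such copy affects one
original equation. So the majority assignment violates no more equations
of $E$ than the given assignment violates in the new list.

Next replace each variable $x$ by variables $x^1,x^2,x^3$ of the three
sorts, and each equation $x+y+z=b$ by
\[
x^1+y^2+z^3=b,\qquad y^1+z^2+x^3=b,\qquad z^1+x^2+y^3=b.
\]
Putting $x^i:=x$ keeps the fraction of violated equations. Conversely,
$x:=x^1+x^2+x^3$ satisfies every equation whose three successors are
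satisfied. So this step lowers $\unsat$ by a factor of at most~$3$.
\end{proof}

\begin{lem}\label{vallem}
If $S$ is a system over $C_0$, then $\val(S)\leq1-\unsat(S)/6$.
\end{lem}

\begin{proof}
Every function from $\F_2$ to $\F_2$ is affine. So a strategy of the
second prover has the form $g(x,a)=s(x)a+t(x)$. Let $c$ be a constraint
$x_1+x_2+x_3=b$ that is violated by the assignment $t$. For
$\alpha\in C_0$ we have
\[
\sum_ig(x_i,\alpha_i)=\sum_is(x_i)\alpha_i+b+1.
\]
The linear form $\sum_is(x_i)\alpha_i$ vanishes on at least half of $C_0$.
For these $\alpha$ the three answers of the second prover do not add up to
$b$, whereas the components of $f(c,\alpha)$ do. The provers then lose for
at least one of the three indices. So they lose with probability at least
$1/6$ on every constraint violated by $t$.
\end{proof}

The parallel repetition of an isomorphism game is again an isomorphism
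game. To see this, let $S$ be a system over $C_0$ and define its power
$S^k$ as follows. The group is $\F_2^k$, and the sorts are indexed by
$\mathbf i=(i_1,\ldots,i_k)\in[3]^k$. Let $\iota$ be the injective linear
map on $(\F_2^3)^k$ given by
\[
\iota(\alpha^1,\ldots,\alpha^k)_{\mathbf i}
:=(\alpha^1_{i_1},\ldots,\alpha^k_{i_k}).
\]
The code of $S^k$ is $\iota(C_0^k)$. The variables are the $k$-tuples of
variables of $S$, and the constraints are the $k$-tuples
$\mathbf c=(c_1,\ldots,c_k)$ of constraints of $S$, with
\[
x_{\mathbf c,\mathbf i}:=(x_{c_1,i_1},\ldots,x_{c_k,i_k})
\qquad\text{and}\qquad
b_{\mathbf c}:=\iota(b_{c_1},\ldots,b_{c_k}).
\]

\begin{obs}\label{powerobs}
If $S$ is $\Delta$-bounded, then $S^k$ is $\Delta^k$-bounded. We have
$\unsat(S^k)\leq k\cdot\unsat(S)$. The isomorphism game of $S^k$ is the
$k$-fold parallel repetition of that of $S$.
\end{obs}

\begin{proof}
The first claim is clear. For the second, apply an optimal assignment to
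each component of a tuple. It satisfies $\mathbf c$ whenever it satisfies
all $c_j$. For the third, a uniformly drawn triple
$(\mathbf c,\iota(\alpha^1,\ldots,\alpha^k),\mathbf i)$ consists of $k$
independent uniform triples $(c_j,\alpha^j,i_j)$. The legal answers of the
first prover are the words $\iota(\beta^1,\ldots,\beta^k)$ with
$\beta^j\in b_{c_j}+C_0$. The referee accepts if, and only if, for every
$j$ the bit $\beta^j_{i_j}$ equals the $j$th bit of the second prover's
answer.
\end{proof}

\begin{theo}\label{nphard}
For every $\epsilon\in(0,1/2)$ there is a $d$ such that the following
problem is NP-hard. Given bipartite graphs $G,H$ of maximum degree at most
$d$, with equally many vertices and equally many edges, distinguish
between
\[
\ov(G,H)\geq1-\epsilon\qquad\text{and}\qquad\ov(G,H)\leq\epsilon.
\]
\end{theo}

\begin{proof}
Let $\rho<1$ be given by Theorem~\ref{razthm} for $\gamma:=\kappa/24$ and
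four answers. Choose $k$ with $\rho^k\leq\epsilon/2$. Given a 3-CNF
formula, apply Theorem~\ref{pcpthm} with $\eta:=\epsilon/k$ and then
Lemma~\ref{normallem}, to obtain a system $S$. Apply Lemma~\ref{degreelem}
to $S^k$ with $\delta:=\epsilon/2$. The code and the bound $\Delta_0^k$
depend only on $\epsilon$. Hence so does $d$, and the reduction runs in
polynomial time.

If the formula is satisfiable, then $\unsat(S^k)\leq\epsilon$, and so
$\ov(G,H)\geq1-\epsilon$. Otherwise $\unsat(S)\geq\kappa/4$, and
$\val(S)\leq1-\gamma$ by Lemma~\ref{vallem}. Then
$\val(S^k)\leq\epsilon/2$ by Observation~\ref{powerobs}, and so
$\ov(G,H)\leq\epsilon$.
\end{proof}

\begin{rem}
Unless $\mathrm P=\mathrm{NP}$, the threshold $1-\epsilon$ cannot be
replaced by $1$, because of~\cite{luk82}. Also, $d$ has to grow as
$\epsilon$ tends to $0$. By Vizing's theorem each graph has a matching
that contains a fraction $1/(d+1)$ of its edges, so the overlap is always
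at least $1/(d+1)$.
\end{rem}

\subsection{The gap}

Taking powers increases the size of a system polynomially, which is too
much for a linear bound on the number of levels. We use random systems
over a longer code instead. The consistency argument below is the familiar
one of Grigoriev~\cite{gri01} and Schoenebeck~\cite{sch08}, in the form
for codes due to Tulsiani~\cite{tul09}. What we have to add is the bound
on the value of the isomorphism game.

\begin{lem}\label{randomlem}
For every $\delta>0$ there are a code $C$, a bound $\Delta$ and
$\lambda>0$ such that, for all sufficiently large $n$, there is a
$\Delta$-bounded system $S$ over $C$ with $\Delta n$ constraints that is
$\lfloor\lambda n\rfloor$-consistent and has $\val(S)\leq\delta$.
\end{lem}

\begin{proof}
Choose a prime $q\geq3$ so large that $h/q+q^2/h!\leq\delta/2$ for
$h:=\lceil\sqrt q\,\rceil$. Let $\Gamma:=\F_q$, $r:=q$ and
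\[
C:=\{(a+a'i)_{i\in\F_q}\colon a,a'\in\F_q\}.
\]
The projection of $C$ to any two coordinates is onto. Hence every non-zero
word of the dual code $C^\perp$ has at least three non-zero entries.
Choose an integer $\Delta\geq1$ with $\delta^2\Delta/2>q^2\ln q$. Each
sort has $n$ variables, and there are $m:=\Delta n$ constraints.

\medskip\noindent
\emph{The variables of the constraints.} For each sort independently,
distribute its variables over the constraints uniformly at random, subject
to each variable being used exactly $\Delta$ times. The \emph{excess} of a
set $T$ of $\tau$ constraints is $r\tau$ minus the number of variables
occurring in $T$. Let $\tau\leq n/2$ and expose the $r\tau$ occurrences one
at a time. Each repeats an earlier variable with conditional probability
at most $\Delta\tau/(\Delta n-\tau)\leq2\tau/n$. So the probability that
some set of $\tau$ constraints has excess at least $5\tau/4$ is at most
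\[
\Bigl(\frac{\mathrm e\Delta n}{\tau}\Bigr)^{\tau}2^{r\tau}
\Bigl(\frac{2\tau}{n}\Bigr)^{5\tau/4}
=\Bigl(\mathrm e\Delta\,2^{r+5/4}\,(\tau/n)^{1/4}\Bigr)^{\tau}.
\]
For a suitable $\lambda\in(0,1/8]$ this is at most $3^{-\tau}$ whenever
$1\leq\tau\leq4\lambda n$. We may thus fix a choice in which every set of
$\tau$ constraints, for $1\leq\tau\leq4\lambda n$, has excess below
$5\tau/4$. In such a set fewer than $5\tau/2$ occurrences belong to
variables that occur in it more than once.

\medskip\noindent
\emph{Consistency.} This part holds for all right-hand sides. A
\emph{combination} is a family $y=(y_c)_c$ of words of $C^\perp$. Its
\emph{size} is the number of $c$ with $y_c\neq0$, and its \emph{equation}
is
\[
\sum_c\sum_iy_{c,i}\,x_{c,i}=\sum_cy_c\cdot b_c.
\]
If $y$ has size $\tau$ with $1\leq\tau\leq4\lambda n$, then more than
$3\tau-5\tau/2=\tau/2$ variables have a non-zero coefficient in this
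equation. For a set $U$ of at most $\lambda n$ variables, let $Y_U$ consist
of the combinations of size at most $2\lambda n$ whose equations have
non-zero coefficients only in $U$. The sum of two of these has size at
most $4\lambda n$ and involves at most $\lambda n$ variables, so its size
is in fact at most $2\lambda n$. Hence $Y_U$ is a vector space. Moreover,
only $y=0$ in $Y_U$ has left-hand side $0$. So the equations from $Y_U$
define a non-empty affine subspace of $\F_q^U$. Let $\mu_U$ be the uniform
distribution on it.

If all variables of a constraint $c$ lie in $U$, then $Y_U$ contains all
combinations supported on $c$, and their equations express that $c$ is
satisfied. If $U'\subseteq U$, then $Y_{U'}$ consists of exactly those
members of $Y_U$ that involve only variables from $U'$. By linear duality
the affine space for $U$ projects onto the one for $U'$. Thus $\mu_{U'}$
is the marginal of $\mu_U$.

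\medskip\noindent
\emph{The right-hand sides.} Draw the $b_c\in\F_q^q$ independently and
uniformly. Fix a strategy $g$ of the second prover. Let $Z_c\in[0,1]$ be
the probability of acceptance, given $c$, when the first prover responds
optimally to $g$. It depends only on $b_c$, so the $Z_c$ are independent.
For fixed $\alpha$ the word $(g(x_{c,i},\alpha_i))_i-b_c$ is uniformly
distributed. The probability that it agrees with some word of $C$ in at
least $h$ positions is at most $q^2\binom qhq^{-h}\leq q^2/h!$. Hence $Z_c$
has expectation at most $h/q+q^2/h!\leq\delta/2$. By Hoeffding's
inequality, the average of the $Z_c$ exceeds $\delta$ with probability at
most $\exp(-\delta^2\Delta n/2)$. There are $q^{q^2n}$ strategies $g$. By
the choice of $\Delta$, some choice of right-hand sides works for all of
them.
\end{proof}

\begin{theo}\label{gapthm}
For every $\epsilon>0$ there are $d$ and $\lambda'>0$ such that, for
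infinitely many $N$, there are bipartite graphs $G,H$ with $N$ vertices,
equally many edges and all degrees between $1$ and $d$, for which
\[
G\equiv_\LC^{\lfloor\lambda'N\rfloor}H
\qquad\text{and}\qquad\ov(G,H)\leq\epsilon.
\]
\end{theo}

\begin{proof}
Apply Lemmas~\ref{randomlem} and~\ref{degreelem}, both with
$\delta:=\epsilon/2$. The resulting graphs have $N=\Theta(n)$ vertices and
overlap at most $\epsilon$. They form an $r$-local pair for a
$\lfloor\lambda n\rfloor$-consistent system. By Lemma~\ref{fraclem} they
are $\LC^k$-equivalent for $k=\lfloor\lambda n/r\rfloor$.
\end{proof}

\subsubsection*{Aside: query complexity}

In the bounded-degree model of property testing, the input is a graph with
vertex set $[N]$ and maximum degree at most $d$. A query $(v,i)$ returns
the $i$th neighbour of $v$, or reports that there is none. Linear lower
bounds in this model were first derived from linear equations by Bogdanov,
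Obata and Trevisan~\cite{bot02}.

\begin{cor}\label{testcor}
For the graphs $G$ of Theorem~\ref{gapthm}, every randomised algorithm
that accepts the graphs isomorphic to $G$ and rejects those of overlap at
most $\epsilon$ with $G$, each with probability at least $2/3$, makes
$\Omega(N)$ queries.
\end{cor}

\begin{proof}
Present $G$ or $H$ with a uniformly random labelling of the vertices and
uniformly random orderings of the adjacency lists. A fixed sequence of $Q$
queries and answers mentions at most $2Q$ labels. Given the tuple of
vertices that carry these labels, the probability that the answers are
correct is determined by the adjacencies within the tuple and the degrees
of its entries. The number of tuples with prescribed adjacencies and
degrees can be expressed in $\LC^{2Q+1}$. So if $2Q+1\leq\lambda'N$, every
sequence of answers is equally likely for $G$ and for $H$. The algorithm
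then accepts both with the same probability.
\end{proof}

For $\epsilon=1/2$ we have $\dist(G,H)\geq N/2$, as no vertex is isolated.
Thus, for a suitable constant degree bound and proximity parameter, testing
isomorphism to a fixed graph takes $\Theta(N)$ queries in the worst case.
The same follows for two input graphs.

\section{Dense graphs}\label{densesec}

We now pack the constraints and variables of a system into about $\sqrt m$
blocks, so that a constant fraction of all pairs of blocks interact. This
is a deterministic form of the birthday repetition of Aaronson,
Impagliazzo and Moshkovitz~\cite{aim14}. As we only aim at a constant gap
in this section, we can afford additional edges that hold the blocks in
place.

\subsection{A rigid frame}

The graphs in the following lemma are robustly self-ordered in the sense
of Goldreich and Wigderson~\cite{gw22}. We need the property for all maps
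and not just for permutations. We identify a graph $R$ with its adjacency
matrix, so that $R_{ii}=0$.

\begin{lem}\label{rigidlem}
For all sufficiently large $\nu$ one can construct, in time
$2^{O(\nu\log\nu)}$, a graph $R$ on $[\nu]$ with the following property.
If a map $\psi\colon[\nu]\to[\nu]$ moves exactly $h$ points, then
$R_{ij}\neq R_{\psi(i)\psi(j)}$ for at least $h\nu/20$ two-element sets
$\{i,j\}$.
\end{lem}

\begin{proof}
Let $\psi$ move $h\geq1$ points. At least $h(\nu-1)/2$ two-element sets
contain a moved point, and at most $h/2$ of these are mapped onto
themselves. On the remaining ones, $\psi$ defines a loop-free digraph of
out-degree at most $1$, and such a digraph is $3$-colourable. A largest
colour class $\Pi_\psi$ has at least $h(\nu-2)/6$ members, and $\psi$ maps
none of them into $\Pi_\psi$.

Let $Z_\psi$ be the number of $\{i,j\}\in\Pi_\psi$ with
$R_{ij}\neq R_{\psi(i)\psi(j)}$. For a uniformly random $R$ these events
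are independent and have probability $1/2$, as we see by first fixing all
entries outside $\Pi_\psi$. So for large $\nu$ the expectation of
$2^{-Z_\psi}$ is $(3/4)^{|\Pi_\psi|}\leq2^{-h\nu/16}$. At most $\nu^{2h}$
maps move exactly $h$ points. Writing $h(\psi)$ for the number of points
moved by $\psi$, we find that
\[
\Phi(R):=\sum_{\psi\neq\mathrm{id}}2^{\,h(\psi)\nu/20-Z_\psi}
\]
has expectation at most $\sum_{h\geq1}\nu^{2h}2^{-h\nu/80}$, which is less
than $1/2$ for large $\nu$. Every $R$ with $\Phi(R)<1$ is as required.

We find such an $R$ by the method of conditional expectations, rounding
the exponents $h(\psi)\nu/20$ up to integers, which at most doubles
$\Phi$. Grouping the members of $\Pi_\psi$ by their images splits $Z_\psi$
into summands that depend on disjoint sets of entries. So each conditional
expectation of $2^{-Z_\psi}$ is a product of polynomially many explicit
terms, and there are $\nu^\nu$ maps to consider.
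\end{proof}

\subsection{Dense companions}

\begin{lem}\label{denselem}
Fix a code $C\leq\Gamma^r$ and a bound $\Delta$. There are $\epsilon_0>0$
and an algorithm that maps a $\Delta$-bounded system $S$ over $C$ with $m$
constraints, in time $2^{O(\sqrt m\log m)}$, to graphs $G,H$ with
$N=2^{\Theta(\sqrt m)}$ vertices such that
\[
\epsilon_0\,(1-\val(S))\,N^2\;\leq\;\dist(G,H)\;\leq\;\unsat(S)\,N^2.
\]
Moreover, $G,H$ is an $O(\sqrt m)$-local pair for $S$.
\end{lem}

\begin{proof}
\emph{The blocks.} Let $s:=\lceil\sqrt m\,\rceil$. Partition the
constraints into blocks of size at most $s$, such that no two constraints
in a block share a variable. A greedy algorithm does this with $O(s)$
blocks, since a constraint conflicts with fewer than $r\Delta$ others and
at most $m/s$ blocks are full. Next partition the variables into blocks of
size at most $s$, such that no two variables in a block occur in the same
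block of constraints. A variable conflicts with at most $\Delta rs$
others, and there are at most $rm$ variables. So again $O(s)$ blocks
suffice.

For a block $P$ of constraints and a block $Q$ of variables there is now
at most one pair $(c,i)$ with $c\in P$ and $x_{c,i}\in Q$. If there is one,
we call $\{P,Q\}$ \emph{active}. There are exactly $rm$ active pairs, and
each block lies in at most $\max(r,\Delta)s$ of them. Add empty blocks
until the total number $\nu=\Theta(s)$ of blocks is large enough for
Lemma~\ref{rigidlem} and each block lies in at most $\nu/60$ active pairs.
We identify the blocks with the vertices of the graph $R$ from that lemma.

\medskip\noindent
\emph{The graphs.} There is one fibre of size $N_0:=|\Gamma|^{rs}$ for
each block, so that $N=\nu N_0$. For a block $P$ of constraints and a
block $Q$ of variables we put
\[
G_P:=C^P\times W_P,\qquad
H_P:=\prod_{c\in P}(b_c+C)\times W_P,\qquad
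G_Q=H_Q:=\Gamma^Q\times W_Q,
\]
where $W_P$ and $W_Q$ are padding sets of the appropriate sizes. The fibre
of an empty block consists of its padding set. In both graphs the edges
are as follows.
\begin{itemize}
\item There are no edges inside a fibre.
\item If $\{P,Q\}$ is active because of $(c,i)$, then a vertex over $P$
with $c$-component $\alpha$ is adjacent to a vertex over $Q$ with
$x_{c,i}$-component $a$ if, and only if, $\alpha_i=a$. We call these
\emph{game edges}.
\item Any other two fibres are joined completely if their blocks are
adjacent in $R$, and not at all otherwise.
\end{itemize}
Each active pair carries $N_0^2/|\Gamma|$ game edges. So $G$ has
$e_0:=rmN_0^2/|\Gamma|$ game edges in all. As $\nu^2=O(m)$, we have
$e_0\geq\epsilon_0N^2$ for a constant $\epsilon_0>0$.

\medskip\noindent
\emph{The upper bound.} Let a shift act on each component separately and
fix the padding. By Observation~\ref{shiftobs}, its errors lie in the
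active pairs that come from violated constraints. For an optimal
assignment there are at most $\unsat(S)\,rmN_0^2\leq\unsat(S)N^2$ errors,
because $rm\leq\nu^2$. The same observation shows that the pair is
$rs$-local, the scope of a block being the set of variables that occur in
it.

\medskip\noindent
\emph{The lower bound.} Let $\phi$ be any bijection. A vertex
\emph{strays} if it and its image lie over different blocks. Let $\theta N$
be the number of straying vertices.

First we count errors that do not lie over active pairs. Draw one vertex
uniformly from each fibre of $G$, independently. Let $\psi$ map each block
to the block under the image of its chosen vertex. The expected number of
points moved by $\psi$ is $\theta\nu$. Taking expectations in
Lemma~\ref{rigidlem}, we find at least $\theta N^2/20$ pairs $\{u,v\}$, in
different fibres, such that the entry of $R$ at the blocks of $u,v$
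differs from its entry at the blocks of $\phi(u),\phi(v)$. Each of these
pairs contains a straying vertex. Given $u$, there are at most $N/60$
vertices $v$ for which $u,v$ lie over an active pair, and at most $N/60$
for which $\phi(u),\phi(v)$ do. Discard all such pairs. The remaining ones
are errors, and their number is at least
\[
\theta N^2\Bigl(\frac1{20}-\frac2{60}\Bigr)=\frac{\theta N^2}{60}.
\]

Now we count errors among the game edges of $G$. Let the provers play as
follows. On the question $(c,\alpha)$, the first prover draws a uniformly
random vertex of $G$ with $c$-component $\alpha$. Unless this vertex
strays, the answer is the $c$-component of its image. On the question
$(x,a)$, the second prover does the same with a random vertex whose
$x$-component is $a$. For a straying vertex any legal answer is given. The
two vertices drawn in a round form a uniformly random game edge. If this
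edge is preserved and neither end strays, the referee accepts. So there
are at most $\val(S)e_0$ such edges. At most $\theta N^2/60$ game edges
have a straying end. Hence at least $(1-\val(S))e_0-\theta N^2/60$ game
edges are errors.

The two sets of errors are disjoint. Together they have at least
$(1-\val(S))e_0$ members.
\end{proof}

\begin{theo}\label{densethm}
There is an $\epsilon_1>0$ for which the following hold.
\begin{enumerate}[label=(\alph*)]
\item For infinitely many $N$ there are $N$-vertex graphs $G,H$ with
$\dist(G,H)\geq\epsilon_1N^2$ that are $\LC^k$-equivalent for some
$k=\Omega(\log N)$.
\item Assume ETH, and let $0<\eta<\epsilon_1$ and $0<\delta<1$. Then no
algorithm distinguishes $\dist(G,H)\leq\eta N^2$ from
$\dist(G,H)\geq\epsilon_1N^2$ in time $N^{O((\log N)^{1-\delta})}$.
\end{enumerate}
In particular, under ETH there is no polynomial-time scheme that
approximates the edit distance up to an additive error $\epsilon N^2$.
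\end{theo}

\begin{proof}
For~(a), apply Lemma~\ref{denselem} to the systems of
Lemma~\ref{randomlem} for $\delta=1/2$. These have value at most $1/2$ and
are $\Omega(m)$-consistent. The resulting pair is $O(\sqrt m)$-local. So
Lemma~\ref{fraclem} applies with $k=\Omega(\sqrt m)=\Omega(\log N)$.

For~(b), start from a 3-CNF formula with $n$ clauses. Apply
Theorem~\ref{pcpthm}, Lemma~\ref{normallem} and Lemma~\ref{denselem}. The
intermediate system has $m\leq n^{1+o(1)}$ constraints. If the formula is
satisfiable, the edit distance is at most $\eta N^2$. Otherwise it is at
least $\epsilon_0\kappa N^2/24$ by Lemma~\ref{vallem}, and this constant
does not depend on $\eta$. An algorithm as in~(b) would therefore decide
satisfiability in time
\[
2^{O(\sqrt m\log m)}+2^{O(m^{1-\delta/2})}=2^{o(n)}.
\]
We let $\epsilon_1$ be the smaller of the two constants obtained.
\end{proof}

\subsubsection*{Aside: logarithmically many variables suffice}

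Part~(a) is optimal up to a constant factor. We include the sampling
argument for completeness, without claiming it as new;
cf.~\cite{afk02,dgnn26}.

\begin{rem}
If $G\equiv_\LC^kH$ for some $k\geq2\epsilon^{-1}\ln N+3$, then
$\dist(G,H)\leq2\epsilon N^2$.
\end{rem}

\begin{proof}
With positive probability, a random tuple of
$\lceil2\epsilon^{-1}\ln N\rceil$ vertices of $G$ meets every symmetric
difference of two neighbourhoods that has size at least $\epsilon N$. Fix
such a tuple, and a tuple of the same $\LC^k$-type in $H$. Partition both
graphs according to adjacency to the entries of these tuples. Two further
variables are available. So corresponding classes have the same size, and
corresponding blocks of $A$ and $B$ contain the same number of ones.

Choose a random row representative and, independently, a random column
representative from each class of $G$. Let $A'$ be the matrix, constant on
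each block, that takes its entries from these representatives. Two rows or
columns from the same class differ in fewer than $\epsilon N$ places. So
$A$ and $A'$ differ in at most $2\epsilon N^2$ entries in expectation, and
hence for some choice. The matrix $B$ differs from the corresponding
blockwise constant matrix in equally many entries. Under any bijection
that respects the classes, $A$ and $B$ thus differ in at most
$4\epsilon N^2$ entries, that is, in at most $2\epsilon N^2$ unordered
pairs.
\end{proof}

\end{document}
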